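\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}{Example}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cD}{\mathcal D}\newcommand{\cI}{\mathcal I}\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}\newcommand{\cQ}{\mathcal Q}\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bH}{\mathbf H}\newcommand{\bK}{\mathbf K}\newcommand{\bL}{\mathbf L}
\newcommand{\bR}{\mathbf R}\newcommand{\bV}{\mathbf V}
\newcommand{\norm}[1]{\Vert #1\Vert}
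\newcommand{\nn}[1]{\lvert\!|\!| #1|\!|\!\rvert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Good variable polynomials and commuting transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that multiple ergodic averages along any good tuple of variable polynomials converge to the expected limit, even for commuting transformations. This solves \cite[Problem~10]{F16} and removes the additional hypothesis from a theorem of Koutsogiannis. We also show that, in averages of commuting transformations, a locally good tuple can be replaced by linear variables without changing the limit, and that ``locally'' cannot be omitted. As a consequence, the iterates $[n^c]$, with $c>0$ not an integer, give the same $L^2$ limit as the iterates $n$ for any number of commuting transformations, as conjectured by Frantzikinakis.
\end{abstract}

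\maketitle

\section{Introduction}

Furstenberg's proof of Szemer\'edi's theorem \cite{Fu} led to the study of the averages
\begin{equation}\label{E:avg}
\frac1N\sum_{n=1}^N T_1^{a_1(n)}f_1\cdots T_\ell^{a_\ell(n)}f_\ell .
\end{equation}
Here $T_1,\dots,T_\ell$ are commuting invertible measure preserving transformations of a standard probability space $(X,\mu)$, the functions $f_i$ are bounded, and limits are taken in $L^2(\mu)$. Convergence was proved by Tao \cite{Tao} for linear iterates and by Walsh \cite{W} for polynomial ones. These theorems do not identify the limit. It was identified by Bergelson \cite{Be} for one weakly mixing transformation, and by Frantzikinakis and Kuca \cite{FK1} for independent polynomials.

We consider polynomials that change with the length of the average. They appear whenever a smooth sequence is expanded on short intervals.

\begin{definition}\label{D:good}
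A \emph{variable polynomial} in $\R^k$ is a sequence $(p_N)_N$ of polynomials $p_N(n)=\sum_{r=0}^d a_{r,N}n^r$, with $a_{r,N}\in\R^k$ and $d$ independent of $N$. Following \cite{F16}, we call it \emph{good} if
\[
\lim_{N\to\infty}\frac1N\sum_{1\le n\le cN}e(\xi\cdot p_N(n))=0\qquad\text{for every }\xi\in\R^k\setminus\{0\}
\]
holds with $c=1$. We call it \emph{locally good} if this holds for every $0<c\le1$.
\end{definition}

Local goodness is equivalent to
\begin{equation}\label{E:coef}
\lim_{N\to\infty}\ \max_{1\le r\le d}N^r\norm{\xi\cdot a_{r,N}}=\infty\qquad\text{for every }\xi\neq0 .
\end{equation}
Indeed, \eqref{E:coef} is sufficient by Weyl's estimate (see Subsection~\ref{SS:nil}). If the maximum is bounded along a subsequence, then $e(\xi\cdot p_N(n))$ is almost constant for $n\le cN$ when $c$ is small.

\begin{example}
The tuples $(n/N^a,n/N^b)$ and $(n/N^a,\dots,n^\ell/N^a)$ from \cite{F16}, where $0<a<b<1$, are locally good. So is $A_Nn^2+n/\sqrt N$, for arbitrary real numbers $A_N$.
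\end{example}

\begin{example}
The sequence $(1+1/N)n$ is good but not locally good.
\end{example}

The first of the following problems is \cite[Problem~10]{F16}. The second is \cite[Problem~2]{Kou}.

\begin{problem}\label{P:1}
Suppose that $(p_{1,N},\dots,p_{\ell,N})_N$ is good and $T$ is ergodic. Must the averages $\frac1N\sum_{n=1}^N\prod_iT^{[p_{i,N}(n)]}f_i$ converge to $\prod_i\int f_i\,d\mu$?
\end{problem}

\begin{problem}\label{P:2}
Suppose that $(p_N)_N$ is good and real valued. Must $\frac1N\sum_{n=1}^N\prod_iT^{i[p_N(n)]}f_i$ have the same limit as $\frac1N\sum_{n=1}^N\prod_iT^{in}f_i$?
\end{problem}

Koutsogiannis \cite[Theorems~2.1 and~2.2]{Kou} answered both questions positively for ``super nice'' families. Such families have bounded coefficients, and the linear polynomials obtained from them by repeated differencing satisfy a recursive growth condition. We know of no stronger result on either problem. We settle both.

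\begin{theorem}\label{T:A}
If $(p_{1,N},\dots,p_{\ell,N})_N$ is good, then for all commuting $T_1,\dots,T_\ell$ and all $f_1,\dots,f_\ell\in L^\infty(\mu)$,
\begin{equation}\label{E:A}
\lim_{N\to\infty}\frac1N\sum_{n=1}^N\prod_{i=1}^\ell T_i^{[p_{i,N}(n)]}f_i=\prod_{i=1}^\ell\E(f_i|\cI(T_i)).
\end{equation}
\end{theorem}

\begin{theorem}\label{T:B}
Let $(p_N)_N$ be a real variable polynomial that is locally good, or is good and has bounded coefficients. Then for all commuting $T_1,\dots,T_\ell$ and all $f_1,\dots,f_\ell\in L^\infty(\mu)$,
\begin{equation}\label{E:B}
\lim_{N\to\infty}\frac1N\sum_{n=1}^N\prod_{i=1}^\ell T_i^{[p_N(n)]}f_i=\lim_{N\to\infty}\frac1N\sum_{n=1}^N\prod_{i=1}^\ell T_i^nf_i .
\end{equation}
\end{theorem}

Goodness alone does not imply \eqref{E:B}: Problem~\ref{P:2}, as stated, has a negative answer (Theorem~\ref{T:counter}).

Theorem~\ref{T:B} is new even when $p_N$ does not depend on $N$. Frantzikinakis conjectured that \eqref{E:B} holds with $[n^c]$ in place of $[p_N(n)]$ for every non-integer $c>0$ (\cite[Problem~5]{F10}, \cite[Problem~29]{F16}), and he proved this for powers of one transformation \cite{F10}. Frantzikinakis and Kuca \cite{FK2} recently proved it for two commuting transformations and weak limits, for a class of Hardy sequences that includes $[\sqrt2n^2+n]$. Corollary~\ref{C:Hardy} gives it for the same class, for every $\ell$, and in $L^2(\mu)$.

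\subsection*{Notation}
We write $e(t)=e^{2\pi it}$ and $\E_{n\le N}=\frac1N\sum_{n=1}^N$. The integer part $[x]$ and the fractional part $\{x\}$ are taken coordinatewise. For real $x$, $\norm x$ is the distance to $\Z$. The $\sigma$-algebra of $H$-invariant sets is $\cI(H)$. By multilinearity, we take functions on probability spaces to be real, except in examples.

\section{Main results and applications}

Our first result gives the exact range of \eqref{E:A}: the formula holds for all systems as soon as it holds for rotations.

\begin{theorem}\label{T:joint}
For a variable polynomial $p_N=(p_{1,N},\dots,p_{\ell,N})$ in $\R^\ell$, the following are equivalent.
\begin{enumerate}
\item[(i)] Formula \eqref{E:A} holds for all commuting transformations and all bounded functions.
\item[(ii)] $\E_{n\le N}\,e(\xi\cdot[p_N(n)])\to0$ for every $\xi\in\R^\ell\setminus\Z^\ell$.
\end{enumerate}
Every good variable polynomial satisfies {\rm(ii)}.
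\end{theorem}

The second allows each coordinate of $p_N$ to act on any number of the functions. Theorem~\ref{T:B} is the case $k=1$.

\begin{theorem}\label{T:lin}
Let $(p_N)_N$ be a variable polynomial in $\R^k$. Assume that
\begin{enumerate}
\item[(a)] it is locally good, or
\item[(b)] $k=1$ and it is good with bounded coefficients.
\end{enumerate}
Then for all commuting measure preserving $\Z^k$-actions $T_1,\dots,T_\ell$ and all $f_1,\dots,f_\ell\in L^\infty(\mu)$,
\begin{equation}\label{E:lin}
\lim_{N\to\infty}\E_{n\le N}\prod_{i=1}^\ell T_i^{[p_N(n)]}f_i=\lim_{M\to\infty}\frac1{M^k}\sum_{m\in\{1,\dots,M\}^k}\ \prod_{i=1}^\ell T_i^mf_i .
\end{equation}
Likewise, for all commuting measure preserving $\R^k$-actions $T_1,\dots,T_\ell$,
\begin{equation}\label{E:flow}
\lim_{N\to\infty}\E_{n\le N}\prod_{i=1}^\ell T_i^{p_N(n)}f_i=\lim_{M\to\infty}\frac1{M^k}\int_{[0,M]^k}\prod_{i=1}^\ell T_i^vf_i\,dv .
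\end{equation}
\end{theorem}

\begin{theorem}\label{T:counter}
There is a good real variable polynomial of degree at most $2$ for which \eqref{E:B} fails with $\ell=2$, $T_1=T$ and $T_2=T^2$, where $T$ is an affine map of a torus.
\end{theorem}

As in \cite{Kou}, the proofs combine characteristic factors with equidistribution. The difference lies in how the factors are found. We transfer the problem to fixed polynomials in a larger group, where we prove a seminorm estimate for whole blocks of functions. Baire's theorem supplies the directions needed for the transfer. This also answers Problems~3 and~4 of \cite{Kou} positively (Corollary~\ref{C:char}).

\subsection{Single sequence consequences}

\begin{corollary}\label{C:Hardy}
Let $a$ be a Hardy field function of polynomial growth such that $|a(t)-cp(t)|/\log t\to\infty$ for all $c\in\R$ and $p\in\Z[t]$. Then for all commuting $T_1,\dots,T_\ell$ and all $f_1,\dots,f_\ell\in L^\infty(\mu)$,
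\[
\lim_{N\to\infty}\E_{n\le N}\prod_{i=1}^\ell T_i^{[a(n)]}f_i=\lim_{N\to\infty}\E_{n\le N}\prod_{i=1}^\ell T_i^nf_i .
\]
\end{corollary}

This is proved in Section~\ref{S:proofs}. The theorem of Furstenberg and Katznelson \cite{FuKa} now gives the following.

\begin{corollary}
Let $b_N(n)$ be $[p_N(n)]$, with $p_N$ as in Theorem~\ref{T:B}, or $[a(n)]$, with $a$ as in Corollary~\ref{C:Hardy}. If $\mu(A)>0$, then
\[
\lim_{N\to\infty}\E_{n\le N}\,\mu\big(A\cap T_1^{-b_N(n)}A\cap\dots\cap T_\ell^{-b_N(n)}A\big)>0 .
\]
\end{corollary}

By the correspondence principle, for any $v_1,\dots,v_\ell\in\Z^D$, every subset of $\Z^D$ of positive upper density contains a configuration $\{x,x+bv_1,\dots,x+bv_\ell\}$ with $b=b_N(n)\ne0$ and $n\le N$.

\subsection{Multiple sequences consequences}
Theorem~\ref{T:A} and Chu's inequality \cite[Lemma~1.6]{Chu} give a lower bound that is sharp for ergodic transformations.

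\begin{corollary}
If $(p_{1,N},\dots,p_{\ell,N})_N$ is good, then for all commuting $T_1,\dots,T_\ell$ and every measurable set $A$,
\[
\lim_{N\to\infty}\E_{n\le N}\,\mu\big(A\cap T_1^{-[p_{1,N}(n)]}A\cap\dots\cap T_\ell^{-[p_{\ell,N}(n)]}A\big)\ge\mu(A)^{\ell+1}.
\]
\end{corollary}

\section{Some background material}

\subsection{Systems and averages}\label{SS:avg}
Let $G=\Z^a\times\R^b$. A \emph{$G$-system} is a measure preserving action $(T^g)_{g\in G}$ on a standard probability space that is strongly continuous on $L^2$. The \emph{suspension} of a $\Z^D$-system is the $\R^D$-system on $X\times[0,1)^D$ in which $t$ acts by $(x,u)\mapsto(T^{[u+t]}x,\{u+t\})$.

Subgroups are always closed, and sums and images of subgroups are replaced by their closures. For a subgroup $H$, fix a homomorphism $\Z^m\to H$ with dense image. Let $\E_{h\in H}$ denote the limit, as $R\to\infty$, of the averages over the images of $\{1,\dots,R\}^m$.

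We use the convergence theorem of Walsh \cite{W} in the form due to Zorin-Kranich \cite{ZK}: for polynomials $P_i\colon\Z^m\to\Z^D$, the averages of $\prod_iT^{P_i(z)}f_i$ converge along every F{\o}lner sequence, always to the same limit. Hence \emph{such averages in several variables can be iterated in any order}. Passing to dense subgroups, the same holds for linear maps into $\R^D$. By continuity, the right side of \eqref{E:flow} exists and equals $\E_{v\in\R^k}\prod_iT_i^vf_i$.

\subsection{Seminorms and factors}
A \emph{list} is a finite sequence $\bH=(H_1,\dots,H_r)$ of subgroups, and $\bH^{\times s}$ is this list repeated $s$ times. The \emph{cube} $X^{[\bH]}$ is the space $X^{\{0,1\}^r}$, with the diagonal action of $G$ and the measure given by
\[
\int\bigotimes_\omega f_\omega\,d\mu^{[\bH]}=\E_{h\in H_1\times\dots\times H_r}\int\prod_\omega T^{\omega\cdot h}f_\omega\,d\mu .
\]
This measure is also preserved by the \emph{side action} $H_j^*$, in which $H_j$ moves only the coordinates with $\omega_j=0$. The coordinate $x_0$ is a factor map onto $X$ that takes $H_j^*$ to $H_j$.

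Put $f^\otimes=\bigotimes_\omega f$. The \emph{box seminorm} is defined by $\nn f_\bH^{2^r}=\int f^\otimes d\mu^{[\bH]}$, with $\nn f_\emptyset=|\int f\,d\mu|$. The \emph{dual functions along $\bH$} are
\[
\cD_\bH(f_\omega)=\E_h\prod_{\omega\ne0}T^{\omega\cdot h}f_\omega=\E\Big(\bigotimes_{\omega\neq0}f_\omega\,\Big|\,x_0\Big).
\]
We write $\cD_\bH f$ when every $f_\omega$ equals $f$. Thus $\ip f{\cD_\bH f}=\nn f_\bH^{2^r}$ for $r\geq1$, and $\cD_Hf=\E(f|\cI(H))$. The Host--Kra seminorm \cite{HK} of order $s$ of $T^v$ is $\nn f_{s,T^v}=\nn f_{(\Z v)^{\times s}}$.

The following facts are standard; see \cite{Ho,TZ,DKS}. For flows, one passes to dense finitely generated subgroups.
\begin{enumerate}
\item[(S1)] The seminorm does not depend on the order of the list. Moreover,
\[
\nn f_{\bH,\bL}^{2^r}=\nn{f^\otimes}_\bL,\qquad
\Big|\int\bigotimes_\omega f_\omega\,d\mu^{[\bH]}\Big|\le\prod_\omega\nn{f_\omega}_\bH,\qquad
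\nn{f\otimes f}_\bH\le\nn f_{\bH,H}^2,
\]
where $f\otimes f$ lives on $X\times X$ and $H$ is any subgroup.
\item[(S2)] The seminorm does not decrease if a group is appended to the list or is replaced by a subgroup. If $r\ge2$, replacing a group by a cocompact subgroup does not affect whether the seminorm vanishes. (The average over that group is then an average of a non-negative uniformly continuous function.)
\item[(S3)] If $f$ is $K$-invariant, each $H_j$ can be replaced by $H_j+K$. If $g$ is invariant under some $H_j$, then $\nn{gf}_\bH\le\norm g_\infty\nn f_\bH$.
\item[(S4)] There is a factor $\cZ_\bH$, with conditional expectation $P_\bH$, such that $P_\bH f=0$ if and only if $\nn f_\bH=0$. It contains each $\cI(H_j)$, and the dual functions along $\bH$ span a dense subspace of $L^2(\cZ_\bH)$. The projection $P_\bH$ commutes with the conditional expectation on any factor, and restricts to the corresponding projection of that factor. In particular, all the $P_\bH$ commute.
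\item[(S5)] For homomorphisms $L_0,\dots,L_m\colon H\to G$ and $1$-bounded functions,
\[
\Big|\E_{h\in H}\int\prod_{j=0}^mT^{L_jh}f_j\,d\mu\Big|\le\nn{f_m}_{(L_m-L_0)H,\dots,(L_m-L_{m-1})H}.
\]
\end{enumerate}
We write $f\in\cZ_\bH$ when $f$ is bounded and $\cZ_\bH$-measurable.

\begin{lemma}\label{L:dual}
Let $\bK=(K_1,\dots,K_r)$. Assume that all given functions, including those used to form dual functions, are $1$-bounded.
\begin{enumerate}
\item[(i)] A dual function along $(\bK,\bL)$ can be written as $\E(g_1\cdots g_ru\,|\,x_0)$, where $g_j$ is a $1$-bounded $K_j^*$-invariant function on $X^{[\bK]}$, and $u$ is a dual function along $\bL$ on $X^{[\bK]}$.
\item[(ii)] If $W$ is a product of dual functions along $\bK$, then $|\ip fW|\le\nn f_\bK$.
\item[(iii)] If $r\ge1$, then
$\ |\ip\phi{\cD_{\bK,A}f}|^{2^r}\le\E_{a\in A}\nn{\phi\cdot T^af}_\bK^{2^r}=\ip{\phi^\otimes}{\E(f^\otimes|\cI(A))}$.
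\end{enumerate}
\end{lemma}

\begin{proof}
(i) Index the functions by pairs $(\omega,\omega')$. Take $u=\cD_\bL(F_{\omega'})$, where $F_{\omega'}=\bigotimes_\omega f_{\omega,\omega'}$. Each remaining factor $f_{\omega,0}(x_\omega)$ has $\omega_j=1$ for some $j$, and is then $K_j^*$-invariant.

(ii) Apply (i), with $\bL$ empty, to each factor of $W$, and form the relatively independent product of the cubes over $X$. On this extension $W=\E(g_1\cdots g_r|X)$, with $g_j$ invariant under $K_j^*$. Now use (S2) and (S3).

(iii) We have $\ip\phi{\cD_{\bK,A}f}=\E_{a\in A}\ip{\phi\cdot T^af}{\cD_\bK(f\cdot T^af)}$. Apply (S1) and H\"older's inequality.
\end{proof}

For $\bK$ empty, the next lemma is the concatenation theorem of Tao and Ziegler \cite{TZ}. Relative concatenation is due to Donoso, Koutsogiannis, Kuca, Sun and Tsinas \cite{DKKST}. We include a proof of the form we need.

\begin{lemma}\label{L:concat}
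We have $\cZ_{\bK,A_1,\dots,A_s}\cap\cZ_{\bK,B_1,\dots,B_t}\subseteq\cZ_{\bK,(A_i+B_j)_{i,j}}$.
\end{lemma}

\begin{proof}
First let $s=t=1$. The case of empty $\bK$ is trivial. Since the projections commute, it suffices to show that a $1$-bounded $f\in\cZ_{\bK,A}\cap\cZ_{\bK,B}$ with $\nn f_{\bK,A+B}=0$ vanishes. Write a dual function $W$ along $(\bK,B)$ as in Lemma~\ref{L:dual}(i), so that $u$ is $B$-invariant. Lemma~\ref{L:dual}(iii), applied on $X^{[\bK]}$ to the side actions $\bK^*$, and (S3) give
\[
|\ip W{\cD_{\bK,A}f}|^{2^r}\le\E_{a\in A}\nn{u\cdot T^af}_{\bK^*}^{2^r}
=\ip{u^\otimes}{\E(f^\otimes|\cI(A))}=\ip{u^\otimes}{\E(f^\otimes|\cI(A+B))}=0 .
\]
Thus $\cD_{\bK,A}f$ is orthogonal to $\cZ_{\bK,B}$, and in particular to $f$. So $\nn f_{\bK,A}=0$, and $f=0$.

If $s=1$, use this case to replace $B_1,\dots,B_t$ one at a time by $A+B_j$, placing the other groups in $\bK$. In general, use the case $s=1$ in the same way to replace each $A_i$ by $(A_i+B_j)_j$.
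\end{proof}

\subsection{Nilmanifolds}\label{SS:nil}
A \emph{nilmanifold} is a quotient $Y=H/\Gamma$ of a nilpotent Lie group by a discrete cocompact subgroup. A \emph{nilsystem} is an action on $Y$ by translations. A \emph{nilsequence} on $\Z^k$ is a sequence $F(b_1^{m_1}\cdots b_k^{m_k}y)$, with $b_j\in H$, $y\in Y$ and $F\in C(Y)$. A \emph{nilflow} is given by a continuous homomorphism $\phi\colon\R^k\to H$, with $H$ connected and simply connected. We use three results.
\begin{enumerate}
\item[(N1)] In an ergodic $\Z^D$-system, $\cZ_{(\Z^D)^{\times s}}$ is an inverse limit of nilsystems (\cite{HK} for $D=1$, and \cite{Gr,CS} in general).
\item[(N2)] Orbit closures of translations and of nilflows are subnilmanifolds, on which the action is minimal and uniquely ergodic \cite{Lei,Ra}.
\item[(N3)] Let $H$ be connected and simply connected, and let $g_N$ be polynomial sequences in $H$ of bounded degree. Suppose that the empirical measures of $(g_N(n)\Gamma)_{n\le N}$ do not converge to the Haar measure. Then there is a non-trivial character $\chi$ of $H$, trivial on $\Gamma$, such that along a subsequence $\chi(g_N(n))=e(\sum_r\theta_{r,N}n^r)$ with $N^r\norm{\theta_{r,N}}$ bounded for $r\ge1$ \cite[Theorem~2.9]{GT}.
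\end{enumerate}
We also use Weyl's estimate \cite[Proposition~4.3]{GT}: if $|\E_{n\le N}\,e(\sum_{r\le d}\theta_rn^r)|\ge\delta$, then there is a positive integer $Q\ll_{d,\delta}1$ with $N^r\norm{Q\theta_r}\ll_{d,\delta}1$ for $1\le r\le d$.

\section{Finding the characteristic factor}

In this section $G$ is $\Z^D$ or $\R^D$. A \emph{subspace} is the intersection of $G$ with the real span of a subset of $G$. Fix a non-principal ultrafilter $\cU$ on $\N$ and put $\E^*=\lim_{N\to\cU}\E_{n\le N}$. Fix also disjoint non-empty finite sets $E,E'$ and variable polynomials $p_{i,N}$, $i\in E\cup E'$, of degree at most $d$ and with coefficients in $G$.

\subsection{Blocks and test functions}
Let $X$ be a $G$-system. A function $\Phi$ on $X^E$ is \emph{elementary} if it is a finite sum of tensor products of bounded functions. For such $\Phi$ put
\[
\Phi_N(n)(x)=\Phi\big((T^{p_{i,N}(n)}x)_{i\in E}\big).
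\]
The formula $\int\Phi\,d\lambda_E=\E^*\int\Phi_N(n)\,d\mu$ defines a self-joining $X_E=(X^E,\lambda_E)$, which we equip with the diagonal action.

Every $1$-bounded array of functions $\Psi_N(n)$ on $X$ defines a $1$-bounded function $F$ on $X_E$ by
\[
\ip F\Phi=\E^*\ip{\Psi_N(n)}{\Phi_N(n)}\qquad(\Phi\text{ elementary}),
\]
since the right side is at most $\norm\Phi_{L^1(\lambda_E)}$ in absolute value. We call $F$ a \emph{test function} if $\Psi_N(n)=\prod_{j\in E'}T^{p_{j,N}(n)}f_{j,N}$ for some $1$-bounded $f_{j,N}$.

We call $E$ \emph{stable} if there are maps $P_i$, either polynomials $\Z\to\Z^D$ or linear maps $\R^k\to\R^D$, such that in every system
\[
\E^*\int\prod_{i\in E}T^{p_{i,N}(n)}f_i\,d\mu=\E_z\int\prod_{i\in E}T^{P_i(z)}f_i\,d\mu
\]
for all bounded $f_i$. Singletons are stable. So is every $E$ if $G=\Z^D$ and the polynomials do not depend on $N$.

\begin{lemma}\label{L:exchange}
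Let $E$ be stable, let $\bH$ be a non-empty list, let $\Phi$ be elementary, and let $F$ be defined by an array $\Psi$.
\begin{enumerate}
\item[(i)] $(X_E)^{[\bH]}=(X^{[\bH]})_E$.
\item[(ii)] $\ip F{\cD_\bH\Phi}=\E^*\ip{\Psi_N(n)}{\cD_\bH(\Phi_N(n))}$ and $\norm{\cD_\bH\Phi}_2^2=\E^*\norm{\cD_\bH(\Phi_N(n))}_2^2$.
\item[(iii)] If $F\in\cZ_\bH$, and either $\E^*\nn{\Phi_N(n)}_\bH=0$ or $\E^*\nn{\Psi_N(n)}_\bH=0$, then $\ip F\Phi=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By stability, the two measures in (i) are given by the same average in $(z,h)$, iterated in two different orders. They agree by Subsection~\ref{SS:avg}.

For (ii), let $\Phi^R$ be the $R$-th finite average in the definition of $\cD_\bH\Phi$. It is elementary and tends to $\cD_\bH\Phi$. So it suffices to show that
\[
\lim_{R\to\infty}\E^*\norm{\Phi^R_N(n)-\cD_\bH(\Phi_N(n))}_2^2=0 .
\]
Expand the square. The three inner products come from elementary functions for the systems $X$, $X^{[\bH]}$ and $X^{[\bH]}\times_XX^{[\bH]}$. By stability we may replace $\E^*$ by $\E_z$, and $\Phi_N(n)$ by the corresponding function $\Phi(z)$. As $R\to\infty$, each of the three then tends to an iterated average in $(z,h,h')$ of
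\[
\int\prod_{\omega\ne0}T^{\omega\cdot h}\Phi(z)\cdot T^{\omega\cdot h'}\Phi(z)\,d\mu .
\]
The three limits are equal, so they cancel.

In the first case of (iii), part (i) gives $\nn\Phi_\bH=0$. In the second, (ii) and Lemma~\ref{L:dual}(ii) give $\ip F{\cD_\bH f}=0$ for all elementary $f$. By approximation this holds for $f=F$, so $F=0$.
\end{proof}

Let $K\ne G$ be a subspace and let $s\ge2$. A bounded function $U$ is \emph{$(K,s)$-uniform} if it is $K$-invariant and $\nn U_{K_1,\dots,K_s}=0$ for all subspaces $K_1,\dots,K_s\supsetneq K$. By (S2) and (S3), its seminorm then vanishes along every list of at most $s$ subgroups none of which is contained in $K$.

The next proposition reduces seminorm estimates to the case of such functions. It is in the spirit of the seminorm smoothing of \cite{FK1}.

\begin{proposition}\label{P:upgrade}
Let $E$ be stable, let $\bV$ be a non-empty list of subspaces, and let $s\ge2$. Suppose that, in every system and for every subspace $K$ containing no member of $\bV$, all test functions are orthogonal to all $(K,s)$-uniform functions on $X_E$. Then every test function belongs to $\cZ_{\bV^{\times s^D}}$. The same holds if we admit throughout only those test functions whose $f_{j,N}$ do not depend on $N$.
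\end{proposition}

\begin{proof}
Let $F$ be a test function and let $\bK$ be a list of length $r$. Let $F^*$ be the test function of the system $X^{[\bK]}$ given by the functions $f_{j,N}^\otimes$. By Lemma~\ref{L:exchange}(i), it lives on $(X_E)^{[\bK]}$. For every $1$-bounded $f$ on $X_E$ and every subgroup $A$,
\begin{equation}\label{E:lift}
|\ip F{\cD_{\bK,A}f}|^{2^r}\le|\ip{F^*}{\E(f^\otimes|\cI(A))}|.
\end{equation}
This is trivial for $r=0$. For $r\ge1$ we may assume that $f$ is elementary. Then rewrite both inner products by Lemma~\ref{L:exchange}(ii), apply Lemma~\ref{L:dual}(iii) for each $N$ and $n$, and use H\"older's inequality.

We prove the following claim by induction on the codimension $c$ of a subspace $K$: \emph{in every system, all test functions are orthogonal to all $K$-invariant $U$ with $\nn U_{\bV^{\times s^c}}=0$.} The case $K=\{0\}$ is the proposition. If $K$ contains a member of $\bV$, then such a $U$ is zero. Assume that it does not, and put $\bL=\bV^{\times s^{c-1}}$.

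We first show that, for every list $\bK$ and every subspace $A\supsetneq K$,
\begin{equation}\label{E:step}
P_{\bK,A}(1-P_{\bK,\bL})F=0 .
\end{equation}
Let $f=(1-P_{\bK,\bL})F$. By (S1) and (S4), the function $\E(f^\otimes|\cI(A))$ has zero seminorm along $\bL$. The claim for $A$ and \eqref{E:lift} give $\ip F{\cD_{\bK,A}f}=0$. Next, $F-f\in\cZ_{\bK,\bL}$, so each product $(F-f)\cdot T^af$ is orthogonal to $\cZ_{\bK,\bL}$ and has zero seminorm along $\bK$. Hence $\ip{F-f}{\cD_{\bK,A}f}=0$, by Lemma~\ref{L:dual}(iii) if $r\ge1$ and directly if $r=0$. Subtracting gives $\nn f_{\bK,A}=0$, which is \eqref{E:step}.

Now let $K_1,\dots,K_s\supsetneq K$ be subspaces, and put $Q_j=P_{K_1,\dots,K_j,\bL^{\times(s-j)}}$. By \eqref{E:step}, $Q_jF=Q_jQ_{j-1}F$ for $1\le j\le s$. The projections commute, so $Q_sF=Q_s\cdots Q_0F$, and therefore $Q_s(1-Q_0)F=0$. Since $Q_0=P_{\bL^{\times s}}$ does not depend on the $K_j$, the function
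\[
U_0=\E\big((1-Q_0)F\,\big|\,\cI(K)\big)
\]
is $(K,s)$-uniform. It is the orthogonal projection of $F$ on the space of $K$-invariant functions annihilated by $Q_0$. By hypothesis, $\norm{U_0}_2^2=\ip F{U_0}=0$. This proves the claim for $K$.
\end{proof}

\subsection{The base case: fixed polynomials}
Here $G=\Z^D$, and neither the polynomials $p_i$ nor the functions $f_j$ depend on $N$. Let $G_{ij}$ be the subspace generated by the non-constant coefficients of $p_i-p_j$.

\begin{proposition}\label{P:fixed}
There is an $s$, depending only on $D$, $d$ and $|E\cup E'|$, such that every test function belongs to $\cZ_{\bV^{\times s}}$, where $\bV=(G_{ij})_{i\in E,\,j\in E'}$.
\end{proposition}

For $|E|=1$, an estimate in terms of the leading coefficients is \cite[Theorem~2.5]{DFKS}. Koutsogiannis, Kuca and Sun \cite{KKS} proved one in terms of the groups $G_{ij}$ for all pairs $i\ne j$; see \cite{HS} for a related argument over finite fields. We need both that $E$ may be a block and that only pairs from $E\times E'$ occur. The proof uses Bergelson's PET induction \cite{Be}, with the moves ordered according to $K$.

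\begin{proof}
We use induction on $|E|$, with $|E\cup E'|$ fixed, and we verify the hypothesis of Proposition~\ref{P:upgrade}. Below, ``bounded'' numbers are bounded in terms of $D$, $d$ and $|E\cup E'|$. Let $K$ contain no member of $\bV$. Let $U$ be a $(K,s)$-uniform function on $X_E$, with $s$ large but bounded. We must show that $\int UV=0$ on $X_{E\cup E'}$, where $V=\bigotimes_{j\in E'}f_j$. Note that $G_{ij}\subseteq K$ defines an equivalence relation on $E\cup E'$, and that $E$ is a union of classes.

\smallskip
\noindent\textbf{Case 1: $E=E_1\sqcup E_2$, where both parts are non-empty unions of classes.}
Let $\bH$ consist of the groups $G_{ij}\not\subseteq K$, each repeated a large but bounded number of times. Let $U_1$, $U_2$, $V'$ be bounded functions of the coordinates in $E_1$, $E_2$, $E'$. By the induction hypothesis, we can replace $U_1$ and $U_2$ in $\int U_1U_2V'$ by their projections on $\cZ_\bH$. So this integral vanishes for $V'=V-P_\bH V$. It follows that $\int UV=\int U\cdot P_\bH V=\int P_\bH U\cdot V=0$.

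\smallskip
\noindent\textbf{Case 2: $E$ is a single class.}
Absorb the constant terms into the functions, and subtract one $p_i$, $i\in E$, from all the polynomials. Then $p_i$ has all its coefficients in $K$ exactly when $i\in E$.

\emph{A larger joining.} Let $Y$ be the joining, defined in the same way as $X_E$, that has one coordinate $y_p$ for each polynomial $p$ of degree at most $d$ with coefficients in $\Z^D$. It contains $X_{E\cup E'}$ as a factor. For a constant $v$ we have $y_{p+v}=T^vy_p$. So the algebra $\mathcal X_p$ of bounded functions of $y_p$ depends only on $p$ modulo constants. The rules
\[
\sigma\colon f(y_p)\mapsto f(y_{p(\cdot+1)}),\qquad S^q\colon f(y_p)\mapsto f(y_{p+q})
\]
define measure preserving transformations that commute with $G$. Put $R_q=S^q\sigma S^{-q}$. Then $R_q$ fixes every element of $\mathcal X_q$, and $R_q^h$ maps $\mathcal X_p$ onto $\mathcal X_{p^{q,h}}$, where
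\[
p^{q,h}(n)=q(n)+(p-q)(n+h).
\]
For $q(n)=cn$ we have $R_q=\sigma T^{-c}$.

Suppose that $q$ has coefficients in $K$, and let $\Phi,\Phi'$ be elementary functions of finitely many coordinates. Lemma~\ref{L:exchange}(ii) gives
\[
\ip{S^q\Phi'}{\E(\Phi|\cI(K))}=\E^*\ip{T^{q(n)}\Phi'(n)}{\E(\Phi(n)|\cI(K))}=\ip{\Phi'}{\E(\Phi|\cI(K))}.
\]
Hence $S^q$ fixes all $K$-invariant functions on $Y$. Consequently,
\begin{equation}\label{E:Rq}
R_q=\sigma T^{-c}\ \text{ on $K$-invariant functions, if $q(n)-cn$ has coefficients in $K$.}
\end{equation}

\emph{Moves.} From now on polynomials are taken modulo constants. For $0\le r\le d$, let $\cP_r$ consist of the polynomials of degree at most $r$ with coefficients in $K$. Let $\cP_{d+r}$ consist of those whose coefficients of degree greater than $r$ lie in $K$. Then $0=\cP_0\subseteq\dots\subseteq\cP_{2d}$, these groups are shift invariant, and
\begin{equation}\label{E:filtr}
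p-q\in\cP_r\ \Longrightarrow\ p^{q,h}-p\in\cP_{r-1}\qquad(r\geq 1).
\end{equation}
A \emph{move} with pivot $q\in\cQ$ replaces a finite set $\cQ$ by $\{p,\,p^{q,h}:p\in\cQ\setminus\{q\}\}$ for some $h$. It corresponds to the following consequence of the mean ergodic theorem, valid for $1$-bounded $F_q\in\mathcal X_q$:
\begin{equation}\label{E:vdC}
\Big|\int F_q\,W\Big|^2\le\E_{h\in\Z}\int W\cdot R_q^hW .
\end{equation}

Any coset of $\cP_r$ can be emptied, using pivots in that coset, in a number of moves bounded in terms of $r$ and $|\cQ|$, whichever values $h$ occur. For $r=0$ one move suffices. For $r\ge1$, such moves bring nothing into the coset from outside. By \eqref{E:filtr}, they also preserve each coset of $\cP_{r-1}$ inside it. So the occupied cosets of $\cP_{r-1}$ can be emptied one after another.

\emph{Families that are linear modulo $K$.} Let $\cQ\subseteq\cP_{d+1}$ be a set that can be emptied in at most $t$ moves. Let $C\subseteq\Z^D$ be a non-empty finite set with $\cQ\subseteq\bigcup_{c\in C}(cn+\cP_d)$, and put $\bR_C=(\langle\sigma T^{-c}\rangle)_{c\in C}$. Then, for $1$-bounded $F_p\in\mathcal X_p$ and $1$-bounded $K$-invariant $W$,
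\begin{equation}\label{E:linear}
\Big|\int W\prod_{p\in\cQ}F_p\Big|\le\nn W_{\bR_C^{\times(t+1)}} .
\end{equation}
This is clear if $\cQ$ is empty. Otherwise apply \eqref{E:vdC} with the first pivot $q\in cn+\cP_d$. The function $W\cdot R_q^hW$ is $K$-invariant, and by \eqref{E:filtr} the same $C$ serves for the new set. By induction on $t$ and \eqref{E:Rq}, the square of the left side is at most
\[
\limsup_{M\to\infty}\E_{h\le M}\nn{W\cdot(\sigma T^{-c})^hW}_{\bR_C^{\times t}}\le\nn W^2_{\bR_C^{\times(t+1)}} .
\]

Apply \eqref{E:linear} to $\cQ_E=\{p_i:i\in E\}$, with $C=\{0\}$ and $W=U-P_{\langle\sigma\rangle^{\times(t+1)}}U$. It shows that $W$ is orthogonal to all functions on $X_E$, and so to $U$. Thus
\begin{equation}\label{E:sigma}
U\in\cZ_{\langle\sigma\rangle^{\times(t+1)}}\qquad\text{for a bounded }t.
\end{equation}

\emph{Reduction to such families.} Call a finite set $\cQ$ \emph{active} if it is disjoint from $\cP_d$ and $\int U\prod_{p\in\cQ}F_p\ne0$ for some $F_p\in\mathcal X_p$. Suppose that $\int UV\ne0$. Then $\{p_j:j\in E'\}$ is active.

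Let $\cQ$ be active and let $q\in\cQ\setminus\cP_{d+1}$. We claim that, for some $h$, the move with pivot $q$ takes $\cQ_E\cup\cQ$ to $\cQ_E\cup\cQ'$ with $\cQ'$ active. By \eqref{E:vdC}, for infinitely many $h$,
\[
\int U\cdot R_q^hU\prod_{p\in\cQ\setminus\{q\}}F_p\cdot R_q^hF_p\neq0 .
\]
By approximation, we can replace $R_q^hU$ by a product of functions from $\mathcal X_{p^{q,h}}$, $p\in\cQ_E$, and keep the integral non-zero. For $p\in\cQ_E$ and $h\ne0$ we have $p^{q,h}\notin\cP_d$, because $q$ has degree at least $2$ modulo $K$. For $p\in\cQ$, the non-constant coefficients of $p^{q,h}$ modulo $K$ are polynomials in $h$ that do not all vanish at $h=0$. So $p^{q,h}\notin\cP_d$ for all but finitely many $h$. This proves the claim.

For $r=2d,2d-1,\dots,d+2$ in turn, use such moves to empty all the cosets of $\cP_{r-1}$ in $\cP_r$ other than $\cP_{r-1}$ itself. We reach an active set of bounded size inside $\cP_{d+1}$. By \eqref{E:linear}, $U'=P_{\bR_C^{\times t'}}U$ is non-zero for a bounded $t'$ and a set $C\subseteq\Z^D\setminus K$ of bounded size. Since the projections commute, $U'$ also satisfies \eqref{E:sigma}. The group generated by $\sigma$ and $\sigma T^{-c}$ contains $T^c$. So Lemma~\ref{L:concat} and (S2) give $U'\in\cZ_\bH$ for a list $\bH$ of bounded length whose members are groups $\Z c$, $c\in C$. As $\ip U{U'}\neq0$, this contradicts the uniformity of $U$.
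\end{proof}

\subsection{The general case}
Now $G=\R^D$. We need much less than goodness.

\begin{definition}
A variable polynomial $(q_N)_N$ is \emph{non-degenerate in} a subspace $V$ if it takes values in $V$ and $\limsup_N|\E_{n\le N}\,e(\xi\cdot q_N(n))|\le1/2$ for all sufficiently small $\xi\in V\setminus\{0\}$.
\end{definition}

\begin{lemma}\label{L:Baire}
Let $q_N(n)=\sum_{r=0}^da_{r,N}n^r$ be non-degenerate in $V$, and let $K$ be a subspace not containing $V$. Then there is $w\in V\setminus K$ such that, for every $\varepsilon>0$, the following holds for a syndetic set of $\tau\in\N$: for $\cU$-most $N$ there are integers $m_r$ with $|m_r|\le\varepsilon N^r$ and
\[
\operatorname{dist}\Big(\sum_{r=1}^dm_ra_{r,N}-\tau w,\ K\Big)\le\varepsilon .
\]
\end{lemma}

\begin{proof}
Projecting onto the orthogonal complement of $V\cap K$ in $V$, we may assume that $V\ne\{0\}$ and $V\cap K=\{0\}$. Consider the discrete groups
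\[
\cL_N=\Big\{\Big(\frac{m_1}N,\dots,\frac{m_d}{N^d},\ \sum_{r=1}^dm_ra_{r,N}\Big):m\in\Z^d\Big\}\subseteq\R^d\times V .
\]
Let $\cL=\{x:\lim_\cU\operatorname{dist}(x,\cL_N)=0\}$ be their limit in the Chabauty topology. Suppose that the span of $\cL$ contains a vector $(0,w)\ne0$. The quotient of this span by $\cL$ is a compact group. So $\tau(0,w)$ is at distance less than $\varepsilon$ from $\cL$ for a syndetic set of $\tau$, and the lemma follows.

Otherwise $\cL$ lies in the graph of a linear map $B\colon\R^d\to V$. Then $(-B^*\xi,\xi)$ belongs to the annihilator $\cL^\perp$ for every $\xi\in V$. Taking annihilators is continuous in the Chabauty topology \cite{Co}. So $(-B^*\xi,\xi)$ is the $\cU$-limit of points $(y_N,\xi_N)\in\cL_N^\perp$, and these satisfy $N^r\norm{\xi_N\cdot a_{r,N}}\le|y_{N,r}|$. Hence each of the open sets
\[
O_M=\bigcup_{N\ge M}\Big\{\xi\in V:\sum_{r=1}^dN^r\norm{\xi\cdot a_{r,N}}<\frac1{20}\Big\}
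\]
is dense in one fixed ball around $0$. By Baire's theorem, $\bigcap_MO_M$ contains arbitrarily small $\xi\ne0$. For such $\xi$ we have $|\E_{n\le N}\,e(\xi\cdot q_N(n))|>2/3$ infinitely often, a contradiction.
\end{proof}

\begin{proposition}\label{P:variable}
Let $E$ be stable, and suppose that $p_{i,N}-p_{j,N}$ is non-degenerate in $V_{ij}$ for all $i\in E$ and $j\in E'$. Then every test function belongs to $\cZ_{\bV^{\times s}}$, where $\bV=(V_{ij})_{i\in E,\,j\in E'}$ and $s$ depends only on $D$, $d$ and $|E\cup E'|$.
\end{proposition}

\begin{proof}
Let $\Pi=E\times E'$. For $\pi=(i,j)$ put $q_{\pi,N}=p_{i,N}-p_{j,N}$.

\smallskip
\noindent\textbf{Step 1: a family of fixed polynomials.}
Let $h=(h_0,\dots,h_L)$ consist of variables $h_0,h_1,h_2$ and one further variable $x_{\pi,u,b}$ for each $\pi\in\Pi$ and $0\le b<u\le d$. Put $\kappa_l=(d+1)^l$ and $\varphi_h(y)=\sum_lh_ly^{\kappa_l}$. Taylor's formula gives
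\begin{equation}\label{E:Taylor}
p_{i,N}(n+\varphi_h(y))=p_{i,N}(n)+\sum_{1\le|\alpha|\le d}y^{\alpha\cdot\kappa}\,\frac{h^\alpha}{\alpha!}\,p_{i,N}^{(|\alpha|)}(n),
\end{equation}
and the exponents $\alpha\cdot\kappa$ are distinct. Let $\Z^{D'}$ have basis $(e_{i,\alpha})$, and define
\[
P_i(y)=\sum_{1\le|\alpha|\le d}y^{\alpha\cdot\kappa}e_{i,\alpha},\qquad g_\pi={\sum_\alpha}'\alpha!\,(e_{i,\alpha}-e_{j,\alpha}).
\]
The last sum runs over the $\alpha$ for which $h^\alpha=x_{\pi,u,b}\,h_2^b\,h_1^{u-1-b}$ with $0\le b<u\le d$. Thus $g_\pi$ is an integer combination of the coefficients of $P_i-P_j$. Let $s_0$ be the integer that Proposition~\ref{P:fixed} gives for the $P_i$, and put $\rho=s_0|\Pi|$.

We verify the hypothesis of Proposition~\ref{P:upgrade} with $2^\rho$ in place of $s$. Let $K$ contain no $V_{ij}$, let $U$ be $1$-bounded and $(K,2^\rho)$-uniform, and let $F$ be the test function defined by $\Psi$. Choose elementary functions $\Phi^m$, bounded everywhere by $1$, with $\norm{U-\Phi^m}_2\le1/m$. For $z\in\N^{\Pi\times\{1,\dots,s_0\}}$ and group elements $t=(t_\pi)_\pi$, write
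\[
\Delta_{z,t}f=\prod_{\omega\in\{0,1\}^{\Pi\times\{1,\dots,s_0\}}}T^{\sum_{\pi,c}\omega_{\pi,c}z_{\pi,c}t_\pi}f .
\]
Let $w_\pi\notin K$ be given by Lemma~\ref{L:Baire} for $q_{\pi,N}$. For $\tau\in\N^\Pi$ put $\tau w=(d!\,\tau_\pi w_\pi)_\pi$. For fixed $z$, fact (S5) bounds $\E_\tau(\int\Delta_{z,\tau w}U)^2$ by a seminorm of $U\otimes U$ along $2^\rho-1$ groups, none of which is contained in $K$. By (S1) and the uniformity of $U$,
\begin{equation}\label{E:null}
\E_{\tau\in\Z^\Pi}\Big(\int\Delta_{z,\tau w}U\,d\lambda_E\Big)^2=0 .
\end{equation}

\smallskip
\noindent\textbf{Step 2: choice of parameters.}
Fix $R\in\N$. In this step and the next, $m$, $m'$, $y$ and the entries of $z$ range over $\{1,\dots,R\}$, and implied constants depend only on $\rho$.

Put $\eta=1/(2LR^{\kappa_L+3})$. Choose $0<\varepsilon\le\eta^d/(2^dd!)$ so small that $\norm{T^v\Phi_N^m(n)-\Phi_N^m(n)}_2\le1/R$ for all $N$, $n$ and $|v|\le\rho R\,d!\,\varepsilon$. A product of syndetic sets has positive lower density. So by \eqref{E:null} we can choose each $\tau_\pi$ in the syndetic set of Lemma~\ref{L:Baire} in such a way that $|\int\Delta_{z,\tau w}U|\le1/R$ for all $z$. For $\cU$-most $N$, we obtain vectors
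\[
t_\pi=d!\sum_{r=1}^dm_{\pi,r}\frac{q_{\pi,N}^{(r)}(0)}{r!},\qquad m_{\pi,r}\in\Z,\quad|m_{\pi,r}|\le\varepsilon N^r,
\]
within $d!\,\varepsilon$ of $d!\,\tau_\pi w_\pi+K$. Since $U$ is $K$-invariant, Lemma~\ref{L:exchange}(ii) gives
\[
\E^*\norm{\Phi^m_N(n)-\E(\Phi_N^m(n)|\cI(K))}_2^2=\norm{\Phi^m-\E(\Phi^m|\cI(K))}_2^2\le1/m^2 .
\]
So, for $\cU$-most $N$, replacing $\tau w$ by $t$ changes $\E_{n\le N}\int\Delta_{z,\tau w}\Phi_N^m(n)$ by $O(1/m+1/R)$. We can therefore fix $N\ge1/\eta$ such that
\begin{equation}\label{E:three}
\begin{aligned}
\E_{n\le N}\int\Delta_{z,t}\Phi_N^m(n)\,d\mu&=O(1/m+1/R),\\
\E_{n\le N}\ip{\Psi_N(n)}{\Phi_N^m(n)}&=\ip F{\Phi^m}+O(1/R),\\
\E_{n\le N}\norm{\Phi_N^m(n)-\Phi_N^{m'}(n)}_2^2&=\norm{\Phi^m-\Phi^{m'}}_2^2+O(1/R).
\end{aligned}
\end{equation}

\smallskip
\noindent\textbf{Step 3: a $\Z^{D'}$-system.}
Put $H=\lceil\eta N\rceil$. Expanding around a point $1\le n\le N$ gives
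\[
t_\pi=\sum_{u=1}^dM_{\pi,u}\,q^{(u)}_{\pi,N}(n),\qquad M_{\pi,u}=\sum_{r=1}^u\frac{d!}{r!\,(u-r)!}(-n)^{u-r}m_{\pi,r}\in\Z .
\]
Here $|M_{\pi,u}|\le2^dd!\,\varepsilon N^u\le H^u$. So we can write $M_{\pi,u}=\sum_{b<u}x_{\pi,u,b}H^b$ with integers $|x_{\pi,u,b}|\le H$ that depend on $n$. Set $h_1=1$ and $h_2=H$, and let $h_0$ range over $\{1,\dots,N_0\}$, where $N_0=\lceil N/R^2\rceil$.

Give $\Omega_R=X\times\{1,\dots,N\}\times\{1,\dots,N_0\}$ the product of $\mu$ and the uniform measures. Let $e_{i,\alpha}$ act on the fibre over $(n,h_0)$ as the element $h^\alpha p_{i,N}^{(|\alpha|)}(n)/\alpha!$ of $\R^D$. This defines a $\Z^{D'}$-system in which \emph{$g_\pi$ acts as $T^{t_\pi}$ on every fibre}.

To each function $f$ that occurs in the $i$-th place of $\Psi$ or of some $\Phi^m$, associate $\hat f(x,n,h_0)=f(T^{p_{i,N}(n)}x)$. By \eqref{E:Taylor}, $P_i(y)$ takes $\hat f$ to $T^{p_{i,N}(n+\varphi_h(y))}f$. Let $\hat\Psi(y)$ and $\hat\Phi^m(y)$ be formed from the $\hat f$ and the $P_i(y)$ just as $\Psi_N(n)$ and $\Phi^m_N(n)$ are formed from the $f$ and the $p_{i,N}(n)$. On each fibre they equal $\Psi_N(n+\varphi_h(y))$ and $\Phi^m_N(n+\varphi_h(y))$.

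We have $\varphi_h(y)=y(h_0+\theta)$, where the integer $\theta$ does not depend on $h_0$ and $|\theta|\le LR^{\kappa_L}H\le N_0/R$. Also $yh_0\le2N/R$. Shifting first $h_0$ and then $n$, we see that the law of $n+\varphi_h(y)$ is within $O(1/R)$, in total variation, of the uniform law on $\{1,\dots,N\}$. Hence \eqref{E:three} yields, on $\Omega_R$,
\begin{equation}\label{E:hat}
\begin{gathered}
\int\Delta_{z,g}\hat\Phi^m(y)=O(1/m+1/R),\qquad\ip{\hat\Psi(y)}{\hat\Phi^m(y)}=\ip F{\Phi^m}+O(1/R),\\
\norm{\hat\Phi^m(y)-\hat\Phi^{m'}(y)}_2^2=\norm{\Phi^m-\Phi^{m'}}_2^2+O(1/R).
\end{gathered}
\end{equation}

\smallskip
\noindent\textbf{Step 4: passage to the limit.}
Let $R\to\infty$ along a subsequence for which the joint law of all the translates of the countably many bounded functions $\hat f$ converges weakly. The limit is a $\Z^{D'}$-system $\Omega$ in which \eqref{E:hat} holds for all $m,m',y,z$, without the terms $1/R$.

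Consider the joining $\Omega_E$ given by the polynomials $P_i$, and the test function $\hat F$ defined by $\hat\Psi$. Average \eqref{E:hat} over $y$, and its first relation also over $z$. The third relation shows that the $1$-bounded functions $\hat\Phi^m$ converge in $L^2(\Omega_E)$ to some $\hat U$. The first shows that $\nn{\hat U}_{(\Z g_\pi)_\pi^{\times s_0}}=0$. The second shows that $\ip{\hat F}{\hat U}=\ip FU$. By Proposition~\ref{P:fixed} and (S2), this inner product is zero.
\end{proof}

\begin{corollary}\label{C:char}
Let $p_{0,N}=0$, let $p_{1,N},\dots,p_{\ell,N}$ be variable polynomials in $\R^D$, and let $a_{j,N}(n)\in\Z^D$ satisfy $a_{j,N}(n)=p_{j,N}(n)+O(1)$. Fix $1\le i\le\ell$ and $v\in\Z^D$. Suppose that, for every $j\ne i$ with $0\le j\le\ell$, the difference $p_{i,N}-p_{j,N}$ is non-degenerate in a subspace containing $v$. Then there is $s=s(D,d,\ell)$ such that, in every $\Z^D$-system,
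\[
\nn{f_i}_{s,T^v}=0\quad\Longrightarrow\quad\lim_{N\to\infty}\E_{n\le N}\prod_{j=1}^\ell T^{a_{j,N}(n)}f_j=0 .
\]
\end{corollary}

\begin{proof}
Let the $f_j$ be $1$-bounded, and let $f_{0,N}$ be the $N$-th average. There is a finite set $B\subseteq\Z^D$ that contains $a_{j,N}(n)-[u+p_{j,N}(n)]$ for all $j$, $N$, $n$ and $u\in[0,1)^D$. Hence
\[
\norm{f_{0,N}}_2^4\le\sum_{b\in B^\ell}\E_{n\le N}\int_{[0,1)^D}\Big(\int f_{0,N}\prod_{j=1}^\ell T^{[u+p_{j,N}(n)]}T^{b_j}f_j\,d\mu\Big)^2du .
\]
Each summand is a correlation in the suspension of $X\times X$, whose $i$-th function is $T^{b_i}f_i\otimes T^{b_i}f_i$. By (S1) and (S2), this function has zero seminorm along every list of $s-1$ subspaces containing $v$. Apply Proposition~\ref{P:variable} with $E=\{i\}$, and recall that $\cU$ was arbitrary.
\end{proof}

With $D=1$, this shows that the nilfactor is characteristic in Problems~\ref{P:1} and~\ref{P:2} for all good polynomials, as asked in \cite[Problems~3 and~4]{Kou}.

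\section{Equidistribution}

In case (a), the next proposition follows the argument of \cite[Section~5]{Kou}, which goes back to \cite{F09}.

\begin{proposition}\label{P:equi}
Let $(p_N)_N$ be as in Theorem~\ref{T:lin}.
\begin{enumerate}
\item[(i)] For every nilflow $\phi$ and every point $y$, the empirical measures of $(\phi(p_N(n))y)_{n\le N}$ converge to the invariant measure of the orbit closure of $y$.
\item[(ii)] For every nilsequence $\psi$ on $\Z^k$, we have $\E_{n\le N}\,\psi([p_N(n)])\to\E_{m\in\Z^k}\psi(m)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) By (N2), we may assume that $y=\Gamma$ and that its orbit is dense in $Y=H/\Gamma$. Suppose that, along a subsequence, the measures converge to a measure $\nu$ other than the Haar measure. Let $\chi$ be given by (N3). By density, $\chi\circ\phi$ is a non-trivial character of $\R^k$. Multiplying its frequency by $d!$, we get $\xi\ne0$ such that $N^r\norm{\xi\cdot a_{r,N}}$, $r\geq1$, is bounded along a further subsequence. In case (a) this contradicts \eqref{E:coef}.

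In case (b), rescale so that $\xi=1$. Along a further subsequence,
\[
p_N(n)=p_N(0)+q(n)+\rho(n/N)+o(1)\qquad\text{uniformly for }1\le n\le N,
\]
with fixed $q\in\Z[t]$ and $\rho\in\R[t]$. For large $Q\in\N$ we have $\int_0^1e(\rho(t)/Q)\,dt\ne0$, so goodness forces $\sum_{n=1}^Qe(q(n)/Q)=0$. Let $P$ be a large prime. Taking Galois conjugates for $Q=P$ and $Q=P^2$, we see that $q$ permutes $\Z/P^2\Z$. Since $q(n+P)\equiv q(n)+Pq'(n)\pmod{P^2}$, no value of $q'$ is divisible by a large prime. The values of a non-constant integer polynomial have infinitely many prime divisors, so $q'$ is a constant $u\ne0$.

Therefore $p_N(n+1)-p_N(n)\to u$ uniformly, and $\nu$ is $\phi(u)$-invariant. Let $Y_0$ be the orbit closure of $y$ under $\phi(u)$. The sets $\phi(t)Y_0$ are minimal and uniquely ergodic for $\phi(u)$, and they cover $Y$. So they are the fibres of a continuous equivariant map $Y\to\R/\Lambda$, where $\Lambda\supseteq u\Z$ is the stabilizer of $Y_0$. Hence $\nu$ is determined by its image in $\R/\Lambda$. By goodness this image is the Haar measure. So $\nu$ is the Haar measure of $Y$, a contradiction.

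(ii) We use two standard liftings. By \cite[Subsection~1.11]{Lei}, we can write $\psi(m)=F(g(m)\Gamma)$, where $H$ is connected and simply connected and $g(v)=b_1^{v_1}\cdots b_k^{v_k}b_0$. Let $\mathrm{Poly}$ be the group of polynomial maps $\R^k\to H$ adapted to the lower central series. Then $\tilde H=\mathrm{Poly}\rtimes\R^k$, with $\R^k$ acting by shifts, is a connected and simply connected nilpotent Lie group. It has the lattice $\tilde\Gamma=\{\gamma:\gamma(\Z^k)\subseteq\Gamma\}\rtimes\Z^k$ (compare \cite[Appendix~C]{GTZ}).

The function $\tilde F((h,v)\tilde\Gamma)=F(h(-\{v\})\Gamma)$ is well defined, and $\psi([v])=\tilde F((1,v)(g,0)\tilde\Gamma)$. It is continuous except where some coordinate of $v$ is an integer. That set is null for every measure invariant under the nilflow $\phi(v)=(1,v)$. So (i) applies to $\tilde F$.
\end{proof}

The following construction shows that (ii) can fail for a good sequence with unbounded coefficients. Thus \cite[Theorem~5.2]{Kou} should be read with the hypothesis \eqref{E:coef}, which is the property that its proof uses.

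\begin{proposition}\label{P:bad}
There are a good real variable polynomial $(p_N)_N$ of degree at most $2$, an irrational $\beta$, and a real $\gamma$ such that
\[
\limsup_{N\to\infty}\big|\E_{n\le N}\,e\big(\beta[p_N(n)]^2+\gamma[p_N(n)]\big)\big|\ge1/2 .
\]
\end{proposition}

\begin{proof}
We construct nested closed squares $J_j$ in $(\R/\Z)^2$ and integers $N_1<N_2<\cdots$, starting from any square $J_0$.

Given $J_{j-1}$, choose coprime integers $A\equiv0$ and $z\equiv1\pmod{j!}$, with $A$ large, such that $(z^3/A,-z/A^2)$ is close to the centre of $J_{j-1}$. This is possible. Take a large $z_0\equiv1\pmod{j!}$ and $A=j!\,(1+vz_0)$. As $v$ runs over the integers of order $z_0^2$, the number $z_0^3/A$ crosses $[1,2]$ in steps $O_j(z_0^{-2})$. Having fixed $v$, take $z=z_0+uA$. Varying $u$ leaves $z^3/A$ unchanged modulo $1$ and moves $z/A^2$ in steps $1/A$.

Choose integers $B,y$ with $A^2\le B<2A^2$ and $Bz=1+A^2y$. Put $q_j(n)=An^2+Bn$ and $N_j=\lceil A^{5/4}\rceil$, and let
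\[
\beta_j=\frac{z^3}A,\qquad\gamma_j=-\frac yB=-\frac z{A^2}+\frac1{A^2B}.
\]
Modulo $1$, we have $\beta_jq_j(n)^2\equiv zn^2/A$ and $\gamma_jq_j(n)\equiv-zn^2/A+n^2/(AB)$. So
\[
\norm{\beta_jq_j(n)^2+\gamma_jq_j(n)}\le N_j^2/(AB)<1/100\qquad(1\le n\le N_j).
\]
Let $J_j\subseteq J_{j-1}$ be a small square near $(\beta_j,\gamma_j)$ on which the bound $1/100$ persists, and whose first projection avoids the $j$-th rational number. Take $(\beta,\gamma)\in\bigcap_jJ_j$.

Define $p_{N_j}(n)=q_j(n)+n/N_j$, and $p_N(n)=n/\sqrt N$ for all other $N$. Since $[p_{N_j}(n)]=q_j(n)$ for $1\le n<N_j$, the lower bound holds.

It remains to check goodness along $N=N_j$. If $\xi\ne0$ is rational and $j$ is large, then $e(\xi p_N(n))=e(\xi(1+1/N)n)$. The average of this tends to $0$ if $\xi\notin\Z$, and it equals $0$ if $\xi\in\Z$. Now let $\xi$ be irrational, and suppose that the averages do not tend to $0$. Weyl's estimate gives a fixed $Q\in\N$ with $\norm{Q\xi A}\ll N^{-2}$ and $\norm{Q\xi B}\ll N^{-1}$ for infinitely many $j$. Write $1=aA+bB$ with $|a|\le B$ and $|b|\le A$. Then $\norm{Q\xi}\ll B/N^2+A/N\to0$, which is impossible.
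\end{proof}

\section{Proof of main results}\label{S:proofs}

\begin{proof}[Proof of Theorems~\ref{T:joint} and~\ref{T:A}]
Let $(p_N)_N$ be good and let $\xi\notin\Z^\ell$. Then $p_N(n)$ is equidistributed modulo $\Z^\ell$. So in $e(\xi\cdot[x])=e(\xi\cdot x)\,e(-\xi\cdot\{x\})$ we may approximate the last factor by trigonometric polynomials. All the resulting frequencies lie in $\xi+\Z^\ell$ and are non-zero, which gives (ii). Next, (i) implies (ii), as one sees from rotations of a torus.

Assume (ii). Since $|e(\xi\cdot x)-e(\xi\cdot[x])|\le1/2$ for small $\xi$, the polynomial $p_{i,N}e_i$ is non-degenerate in $\R e_i$. Likewise $p_{i,N}e_i-p_{j,N}e_j$ is non-degenerate in $\R e_i+\R e_j$ for $i\ne j$. By Corollary~\ref{C:char}, there is $s$ such that the averages in \eqref{E:A} tend to $0$ whenever $\nn{f_i}_{s,T_i}=0$ for some $i$.

Form a sequence $a\colon\N\to\Z^\ell$ by writing, for $N=1,2,\dots$ in turn, $N!$ copies of the block $([p_N(n)])_{n\le N}$. Let $v$ be a bounded function from $\Z^\ell$ to a Hilbert space. Then $\E_{m\le M}\,v(a(m))$ converges if and only if $\E_{n\le N}\,v([p_N(n)])$ does, and the limits agree. Indeed, one block is negligible compared with everything before it, while the copies of the $N$-th block outweigh everything before them.

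So $a=(a_1,\dots,a_\ell)$ has two properties. First, the averages \eqref{E:avg} tend to $0$ whenever some $\nn{f_i}_{s,T_i}$ vanishes. Second, $\E_{m\le M}\,e(\xi\cdot a(m))\to0$ for all $\xi\notin\Z^\ell$. By the criterion of Frantzikinakis and Kuca \cite[Theorem~2.1]{FK1}, these two properties imply that \eqref{E:avg} converges to $\prod_i\E(f_i|\cI(T_i))$ in every system. Returning to the blocks gives (i).
\end{proof}

\begin{lemma}\label{L:integer}
Suppose that arbitrary vectors $p_N(n)\in\R^k$ satisfy \eqref{E:flow} for all commuting $\R^k$-actions and all bounded functions. Then they satisfy \eqref{E:lin}.
\end{lemma}

\begin{proof}
Flows on tori show that $p_N(n)$ is equidistributed modulo $\Z^k$. Apply \eqref{E:flow} to the suspension of the $\Z^{k\ell}$-system, and restrict to $X\times[0,\eta)^{k\ell}$. There the integrand at $v$ equals $\prod_iT_i^{[v]}f_i$, unless some coordinate of $\{v\}$ exceeds $1-\eta$. On both sides of \eqref{E:flow}, such $v$ have limiting frequency at most $k\eta$. Let $\eta\to0$.
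\end{proof}

\begin{proof}[Proof of Theorems~\ref{T:lin} and~\ref{T:B}]
By Lemma~\ref{L:integer}, it suffices to prove \eqref{E:flow}. We use induction on $\ell$, the case $\ell=0$ being trivial.

Regard $T_1,\dots,T_\ell$ as an action of $G=(\R^k)^\ell$. Thus $T_i^v=T^{\iota_iv}$, where $\iota_i$ is the $i$-th inclusion. Put
\[
\iota_0=0,\qquad V_{ij}=(\iota_i-\iota_j)\R^k,\qquad\bK_m=(V_{mj})_{0\le j<m}.
\]
By goodness, $(\iota_i-\iota_j)p_N$ is non-degenerate in $V_{ij}$ for $i\neq j$.

Let $J$ be a non-empty proper subset of $\{0,\dots,\ell\}$. Composing with the inverse of $T_{\min J}$ and using the induction hypothesis, we get
\[
\E_{n\le N}\int\prod_{i\in J}T_i^{p_N(n)}f_i\,d\mu-\E_{v\in\R^k}\int\prod_{i\in J}T_i^vf_i\,d\mu\longrightarrow0,
\]
uniformly in $1$-bounded $f_0$. In particular, every non-empty $E\subseteq\{1,\dots,\ell\}$ is stable. Let $m=\max J\ge1$ and let $\bH$ be a non-empty list. Applying the last formula and (S5) on $X^{[\bH]}$ gives
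\begin{equation}\label{E:short}
\nn{f_m}_{\bK_m,\bH}=0\quad\Longrightarrow\quad\lim_{N\to\infty}\E_{n\le N}\,\nn{\textstyle\prod_{i\in J}T_i^{p_N(n)}f_i}_\bH=0 .
\end{equation}
Here $f_0$ may depend on $N$. The same implication holds for the average over $v\in\R^k$.

Call $f$ \emph{structured} if $f\in\cZ_{G^{\times s}}$ for some $s$. We show by induction on $m=0,\dots,\ell$ that \eqref{E:flow} holds, in every system, whenever $f_{m+1},\dots,f_\ell$ are structured. The case $m=\ell$ is the theorem.

\smallskip
\noindent\textbf{Step 1: the case $m=0$.}
Let $Q\in\N$ and $\Lambda=Q^{-1}\Z^{k\ell}$. By (S2), all the $f_i$ belong to $\cZ_{\Lambda^{\times s}}$ for some $s$. This remains true in almost every ergodic component of the $\Lambda$-action. We claim that
\[
\lim_{N\to\infty}\E_{n\le N}\prod_iT_i^{[Qp_N(n)]/Q}f_i=\E_{z\in\Z^k}\prod_iT_i^{z/Q}f_i .
\]
By ergodic decomposition, (N1) and approximation, it suffices to check this for continuous functions on a nilsystem. There it holds at every point, by Proposition~\ref{P:equi}(ii) for $Qp_N$. Letting $Q\to\infty$ and using strong continuity gives \eqref{E:flow}.

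\smallskip
\noindent\textbf{Step 2: for $m\ge1$, we may assume that $f_m\in\cZ_{\bK_m,G^{\times s}}$ for some $s$.}
To show that an average tends to $0$ in $L^2$, we pair it with itself, viewed as a function $f_0$ that depends on $N$.

Let $m<\ell$. By linearity and approximation, we may take $f_{m+1},\dots,f_\ell$ to be dual functions along $G^{\times s}$. Lemma~\ref{L:dual}(ii) then gives
\[
\Big|\int\prod_{i=0}^\ell T_i^vf_i\,d\mu\Big|\ll\nn{\textstyle\prod_{i=0}^mT_i^vf_i}_{G^{\times s}} .
\]
By \eqref{E:short}, both sides of \eqref{E:flow} vanish when $\nn{f_m}_{\bK_m,G^{\times s}}=0$, as required.

Let $m=\ell$. Take a partition $\{0,\dots,\ell\}=E\sqcup E'$ with $E\neq\emptyset$ and $0\in E'$, and put $\bV_E=(V_{ij})_{i\in E,\,j\in E'}$. Let $s$ be given by Proposition~\ref{P:variable}, and suppose that $\nn{f_\ell}_{\bK_\ell,\bV_E^{\times s}}=0$. Apply \eqref{E:short} with $\bH=\bV_E^{\times s}$ and with $J$ equal to the part that contains $\ell$. Proposition~\ref{P:variable} and Lemma~\ref{L:exchange}(iii), for arbitrary $\cU$, show that the left side of \eqref{E:flow} is $0$. So is the right side, by (S5).

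We may therefore apply all the commuting projections $P_{\bK_\ell,\bV_E^{\times s}}$ to $f_\ell$. By Lemma~\ref{L:concat}, the result belongs to $\cZ_{\bK_\ell,\bH}$, where every member of $\bH$ is a sum that contains one group $V_{ij}$ from each list $\bV_E$. The pairs $\{i,j\}$ in such a sum cross every partition, so they form a connected graph on $\{0,\dots,\ell\}$. Hence every member of $\bH$ equals $G$.

\smallskip
\noindent\textbf{Step 3: passage to an extension.}
We use Host's magic extension \cite{Ho}. Extensions in which $\cZ_{\bK_m,G^{\times s}}$ is generated by invariant functions and a nilfactor were constructed by Leng \cite{Leng}; see also \cite{FK2}. We do not need the optimal order, and for our purpose concatenation suffices.

We may assume that $f_m$ is a dual function along $(\bK_m,G^{\times s})$. On $X^*=X^{[\bK_m]}$, for $0\le j<m$, let $S_j^v$ be the $j$-th side action of $(\iota_m-\iota_j)v$. Let $\bar S_j^v$ be the action of the same element on the opposite side. Then $S_j^v\bar S_j^v$ belongs to the diagonal action of $G$. By Lemma~\ref{L:dual}(i),
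\[
f_m=\E(g_0\cdots g_{m-1}\,u\,|\,x_0),
\]
where $g_j$ is $S_j$-invariant and $u\in\cZ_{G^{\times s}}$ for the diagonal action.

Every coordinate of $X^*$ is fixed by $S_j$ or by $\bar S_j$. So $\cZ_{S_j,\bar S_j}$ is the whole $\sigma$-algebra, and it contains $u$. Apply Lemma~\ref{L:concat} once for each $j$. It gives $u\in\cZ_{\tilde G^{\times2^ms}}$, where $\tilde G=G\times(\R^k)^m$ acts by the diagonal action and the $S_j$.

Define a new action of $G$ on $X^*$ by
\[
T_j^*=S_0S_j^{-1}\quad(0\le j<m),\qquad T_m^*=S_0,\qquad T_i^*=\text{the diagonal action of }T_i\quad(i>m).
\]
It extends $X$ through $x_0$. It is the action of a subgroup of $\tilde G$, so $u$ is structured for it. So are the lifts of $f_{m+1},\dots,f_\ell$. Moreover, $(T_m^*)^vg_j=(T_j^*)^vg_j$. Therefore, for every $v$,
\[
\prod_{i=1}^\ell T_i^vf_i=\E\Big(g_0\prod_{j=1}^{m-1}(T_j^*)^v(f_jg_j)\cdot(T_m^*)^vu\cdot\prod_{i=m+1}^\ell(T_i^*)^vf_i\ \Big|\ x_0\Big).
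\]
The case $m-1$, applied on $X^*$, now gives \eqref{E:flow}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:counter}]
Take $p_N$, $\beta$, $\gamma$ from Proposition~\ref{P:bad}. On $(\R/\Z)^3$ let
\[
T(x,y,z)=(x+\beta/2,\ y+2x+\beta/2,\ z+\gamma),\qquad f_1=e(z-2y),\qquad f_2=e(y).
\]
Then $T^mf_1\cdot T^{2m}f_2=e(z-y)\,e(\beta m^2+\gamma m)$. The right side of \eqref{E:B} is $0$ because $\beta$ is irrational, while the averages on the left do not tend to $0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:Hardy}]
We expand on short intervals, as in \cite{F09,F10}. Enlarge the Hardy field so that it contains $\R(t)$. Choose $d\ge2$ with $a^{(d)}(t)\to0$. Then $w(t)=t^d|a^{(d)}(t)|$ has a limit in $[0,\infty]$. We will find lengths $N(M)\to\infty$, with $N(M)=o(M)$, and polynomials $q_M$ of degree at most $d$ such that $a(M+n)=q_M(n)+o(1)$ uniformly for $1\le n\le N(M)$.

Suppose that $w(t)\to\infty$. By l'H\^opital's rule, $ta^{(d+1)}(t)/a^{(d)}(t)$ has the same limit as $\log|a^{(d)}(t)|/\log t$, and this limit lies in $[-d,0]$. So $|a^{(d+1)}(t)|\ll|a^{(d)}(M)|/M$ for $t\ge M$. Take $N(M)=[Mw(M)^{-2/(2d+1)}]$, and let $q_M$ be the Taylor polynomial of degree $d$ at $M$. The error is $O(w(M)^{-1/(2d+1)})$. The leading coefficient $c_M$ satisfies $c_M\to0$ and $N(M)^d|c_M|\to\infty$.

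Suppose instead that $w$ is bounded. Integration gives $a=P+g$, with $P\in\R[t]$ and $g'(t)=O(1/t)$. Take $N(M)=[\sqrt M]$ and $q_M(n)=P(M+n)+g(M)$. By the hypothesis on $a$, the polynomial $\xi P$ has an irrational non-constant coefficient for every $\xi\ne0$.

Take any sequence of values of $M$ along which $N(M)$ is strictly increasing. Put $p_{N(M)}=q_M$, and $p_N(n)=n/\sqrt N$ for the remaining $N$. This variable polynomial is locally good. In the first case this follows from \eqref{E:coef}, and in the second from Weyl's theorem on well distribution. By \eqref{E:flow} and strong continuity, for commuting flows the averages of $\prod_iT_i^{a(n)}f_i$ over $M<n\le M+N(M)$ converge, as $M\to\infty$, to $\E_{v\in\R}\prod_iT_i^vf_i$. Partitioning a tail of $\N$ into consecutive intervals of this kind, we get the same limit for the averages over $n\le N$. Lemma~\ref{L:integer} completes the proof.
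\end{proof}

\subsection{Closing comments and problems}
Problems~1, 3 and~4 of \cite{Kou} have positive answers. Problem~2 has a positive answer for locally good sequences and for good sequences with bounded coefficients, and a negative answer in general. Our method is qualitative and concerns only $L^2$ convergence, so it does not address \cite[Problem~5]{Kou}. The following case of that problem is a natural next step.

\begin{problem}
Do the averages in \eqref{E:A} converge almost everywhere when $p_{i,N}(n)=n^i/N^a$ and $0<a<1$?
\end{problem}

\end{document}
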